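\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\tX}{\widetilde X}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\pft}{\noindent{\bf Proof of the theorem}: }
\newcommand{\qed}{\hfill{\bf q.e.d.}\par}

\title{\bf Singular Riemannian Foliations of $S^n$\\ with Orbifold Leaf Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that the leaf space of a singular Riemannian foliation of the unit sphere is a Riemannian orbifold of dimension at least two. We show that it is covered by a weighted projective space or by a round sphere of curvature $1$ or $4$. This was known for regular foliations and for group actions. As a consequence, the rigidity of the Hopf fibrations extends to base manifolds with boundary.
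\end{abstract}

\section{Introduction}

Gromoll and Grove \cite{GG2} classified the Riemannian foliations of round spheres with leaves of dimension at most three. Their work shows that a nontrivial Riemannian submersion of a round sphere with connected fibres is a Hopf fibration, except possibly in the case $S^{15}\to M^8$. Ranjan \cite{Ran} settled that case for substantial submersions, and Wilking \cite{Wil} removed this hypothesis. Lytchak and Wilking \cite{LW} then proved that a nontrivial Riemannian foliation of $S^n$ either is the Hopf fibration $S^{15}\to S^8(1/2)$ or comes from an isometric action of $\R$ or $S^3$ with discrete isotropy groups. For the other rank one symmetric spaces see \cite{RSW}.

In all these results the leaves have the same dimension. Many more examples appear once the dimension is allowed to drop. Among them are Radeschi's Clifford foliations \cite{Rad}, which are mostly inhomogeneous and whose leaf spaces include hemispheres of curvature $4$ in every dimension $\ge2$. This raises the following question:

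{\it Which manifolds with boundary, and more generally which orbifolds, can be the base when the fibres are allowed to degenerate?}

For group actions Gorodski and Lytchak \cite{GL} gave the answer. Here a weighted projective space is the quotient of a unit sphere by an almost free linear action of $S^1$ or $S^3$, with the quotient metric.

{\it If a compact group $G$ acts isometrically on $S^n$ and $S^n/G$ is a Riemannian orbifold, then the universal orbifold cover of $S^n/G$ is a weighted projective space or has constant curvature $1$ or $4$.}

Their proof uses representation theory and a reduction which has no analogue for foliations. They remark that they know no geometric reason why the curvature could not be constantly $9$. We show that the group is not needed.

\begin{theorem}\label{main}
Let $\F$ be a singular Riemannian foliation of the unit sphere $S^n$ with closed leaves, whose leaf space $X$ is a Riemannian orbifold of dimension $m\ge2$. Then the universal orbifold cover of $X$ is a weighted complex or quaternionic projective space, or a round sphere of curvature $1$ or $4$.

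If $\F$ has a singular leaf, then either $X$ is the quotient of $S^m(1)$ or $S^m(1/2)$ by a finite reflection group, or $m=2$ and $X$ is the quotient of a weighted complex projective line by a dihedral group.
\end{theorem}

By \cite{LT}, the orbifold hypothesis says exactly that the O'Neill tensor is bounded on the union of the regular leaves. For smooth bases we obtain a classification up to congruence.

\begin{theorem}\label{bdry}
Let $\F$ be a singular Riemannian foliation of $S^n$ with closed leaves, whose leaf space is a Riemannian manifold, with or without boundary, of dimension $m$ with $2\le m<n$. Then $\F$ is congruent to a Hopf fibration, to a Clifford foliation, or to the foliation by the orbits of $SO(n+1-m)\subset SO(n+1)$.
\end{theorem}

The case of empty boundary is the theorem of \cite{GG2,Ran,Wil}. We quote the regular case, and all our work concerns foliations with singular leaves. When $X$ is covered by a manifold, we show in Sections 3 and 4 that the cover is a round sphere $S^m(1/d)$, and in Sections 5 and 6 that $d\le2$. Section 7 treats the remaining orbifolds.

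\noindent{\bf Acknowledgement:} The idea of exploiting the closed geodesics of the base is Wilking's \cite{Wil}. For group actions, the passage of Grauert tubes to quotients is due to Aguilar \cite{Ag}. The cycles in Lemma \ref{BSlemma} are those of Bott and Samelson \cite{BS}, and Section 6 is inspired by M\"unzner's work on isoparametric hypersurfaces \cite{Mu}.

\section{The Group of the Foliation}

In this section we describe $X$ as an orbifold. A singular Riemannian foliation is a smooth singular foliation by connected leaves such that a geodesic orthogonal to one leaf is orthogonal to every leaf it meets. Such geodesics are called horizontal. Leaves of maximal dimension are regular, and the others are singular. Until Section 8, $\F$ is as in Theorem \ref{main} and has a singular leaf.

\begin{theorem}\label{group}
The regular leaves have trivial holonomy and correspond to the interior points of $X$. One of the following holds:
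\begin{itemize}
\item[(a)] $X=\tX/W$, where $\tX$ is a Riemannian manifold diffeomorphic to $S^m$ and $W$ is a finite group generated by reflections;
\item[(b)] $m=2$ and $X$ is a disc with one corner, or with two corners of different angles.
\end{itemize}
\end{theorem}

\pf The orbifold $X$ has curvature $\ge1$, and it has nonempty boundary by \cite[Theorem 1.6]{Ly}. If $m\ge3$, its universal cover is therefore a manifold diffeomorphic to $S^m$ \cite[Theorem 1.5]{GL}. By \cite[Theorem 1.8]{Ly} for $m\ge3$, and by \cite[Corollary 1.7]{Ly} for $m=2$, no regular leaf has holonomy and the local groups of $X$ are reflection groups. The underlying space of $X$ is simply connected because the leaves are connected. Hence the orbifold fundamental group, which is finite by Myers' theorem, is generated by reflections. If $m=2$ then $X$ is a disc with corners, and such a disc is covered by a manifold unless it is as in (b). \qed

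We shall use the following facts from \cite{LT}; see also \cite{Wie}. Horizontal geodesics project to orbifold geodesics of $X$. The normal space of each leaf carries an isoparametric foliation, the {\it slice}, whose Weyl group is the local group of $X$. Thus every mirror has a multiplicity $\ge1$, and the dimension of a leaf falls short of the regular dimension by the total multiplicity of the mirrors through it.

If $L$ is a regular leaf and $\xi$ is a basic unit normal field along $L$, then
\begin{equation}\label{ht}
h_t(x)=\cos t\;x+\sin t\;\xi(x)
\end{equation}
is a submersion of $L$ onto a leaf. Let $c$ be the projected geodesic. The multiplicity of $h_t(x)$ as a focal point of $L$ is
\begin{equation}\label{focal}
\dim L-\dim h_t(L)+(\mbox{multiplicity of $c(t)$ as a conjugate point of $c(0)$}).
\end{equation}
Since we are in the unit sphere, these numbers add up to $\dim L$ over $0<t<\pi$. Taking $t=\pi$ in (\ref{ht}), we also see that the antipodal map preserves $\F$.

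\section{Jacobi Fields on the Leaf Space}

In this section we solve the Jacobi equation of $X$. Let $v$ be a unit tangent vector in an orbifold chart. In a parallel frame normal to the geodesic with initial vector $v$, let $Y_0,Y_1$ be the matrix Jacobi fields with $Y_0(0)=Y_1'(0)=I$ and $Y_0'(0)=Y_1(0)=0$. Put $f_v=Y_0^{-1}Y_1$.

\begin{theorem}\label{resolvent}
There is $R>0$ such that for every $v$
\begin{equation}\label{pf}
f_v(t)=\sum_{i=1}^{n-1}\frac{P_i}{\cot t-s_i},
\end{equation}
where $s_i\in[-R,R]$ and the $P_i$ are positive semidefinite with $\sum P_i=I$.
\end{theorem}

\pf First let $v$ be based at an interior point, and let $\xi$ be a horizontal lift of $v$. Split $\xi^\perp=\cV\oplus\cH$ into its vertical and horizontal parts. Let $S$ be the shape operator of the leaf in the direction $\xi$, and let $A=A_\xi:\cH\to\cV$ be given by the O'Neill tensor. Normal Jacobi fields of $S^n$ have the form $J(t)=a\cos t+b\sin t$ with $a,b\in\xi^\perp$. By O'Neill's formulas, $J$ comes from a variation through horizontal geodesics exactly when
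$$b_\cV=-Sa_\cV-Aa_\cH .$$
It then projects to the Jacobi field of $X$ with initial value $a_\cH$ and initial derivative $b_\cH+A^*a_\cV$.

Fix a generic $t$ and a vector $\eta\in\cH$, and put
$$\lambda=\cot t,\qquad B=\begin{pmatrix}S&A\\A^*&0\end{pmatrix},\qquad a=(\lambda-B)^{-1}\eta,\qquad b=-\lambda a .$$
Then $J$ satisfies the condition above, vanishes at time $t$, and projects to $Y_0a_\cH-Y_1\eta$. Hence $f_v(t)\eta=a_\cH$, that is,
\begin{equation}\label{schur}
f_v(t)=\mathrm{pr}_\cH(\lambda-B)^{-1}|_\cH=\big(\lambda-A^*(\lambda-S)^{-1}A\big)^{-1}.
\end{equation}
Diagonalizing $B$ gives (\ref{pf}). By compactness there is $\varepsilon\in(0,\pi/2)$ such that $Y_0$ is invertible on $(-\varepsilon,\varepsilon)$ for all $v$. So $|s_i|\le R=\cot\varepsilon$ whenever $P_i\ne0$. The data $(P_i,s_i)$ now range over a compact set, and the formula passes to the limit at boundary points. \qed

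\begin{corollary}\label{analytic}
The orbifold metric of $X$ is real analytic.
\end{corollary}

\pf The Wronskian identity gives $f_v'=(Y_0^*Y_0)^{-1}$, so $Y_1^*Y_1=f_v(f_v')^{-1}f_v$. By (\ref{pf}), the coefficients $g_{ij}(tv)$ of the metric in normal coordinates are therefore holomorphic in $t$ on a fixed disc, with a bound independent of $v$. Their homogeneous Taylor polynomials of degree $l$ are thus bounded by $C^{l+1}$ on real unit vectors, and hence, with a larger $C$, on complex unit vectors. So the Taylor series converge to $g_{ij}$ near the origin. Changes of normal coordinates are isometries between analytic metrics, and hence are analytic. \qed

\section{The Metric on the Universal Cover}

In this section and the next two we are in case (a) of Theorem \ref{group}.

\begin{theorem}\label{round}
The manifold $\tX$ is isometric to $S^m(1/d)$ for some integer $d\ge1$.
\end{theorem}

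A complex structure on a neighbourhood of the zero section of $T\tX$ is {\it adapted} if $s+i\tau\mapsto\tau\dot c(s)$ is holomorphic for every geodesic $c$. For an analytic metric such a structure exists near the zero section \cite{Sz}. If it extends to all of $T\tX$, one says that the Grauert tube is {\it entire}.

\begin{lemma}\label{entire}
The Grauert tube of $\tX$ is entire.
\end{lemma}

\pf By (\ref{pf}), the functions $f_v$ are holomorphic on the simply connected domain $\Omega=\C\setminus\{t\in\R:|t|\ge\varepsilon\}$, and are bounded on compact subsets uniformly in $v$. Also $\mathrm{Im}\,f_v(t)$ is positive definite for $\mathrm{Im}\,t>0$, because then $\mathrm{Im}\cot t<0$.

We claim that $f_v(t)$ is jointly analytic in $v$ and $t\in\Omega$. Let $\chi$ map the unit disc conformally onto $\Omega$ with $\chi(0)=0$, and write $f_v(\chi(w))=\sum a_l(v)w^l$ in a local analytic frame. By Corollary \ref{analytic}, the $a_l$ are holomorphic and bounded by $C^{l+1}$ on a fixed complex neighbourhood of a given $v_0$. For real $v$ they are bounded by $C_s s^{-l}$, for every $s<1$. Given $s'<s$, the two-constants theorem yields a bound $C's'^{-l}$ on a smaller complex neighbourhood of $v_0$. This proves the claim.

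By \cite{LS} (see also \cite[Section 2]{BL}), the adapted structure $J$ at $\tau v$, for small $\tau>0$, is a universal rational expression in the real and imaginary parts of $f_v(i\tau)$, in which only $\mathrm{Im}\,f_v(i\tau)$ is inverted. This expression defines an analytic tensor field for all $\tau>0$. The equation $J^2=-1$, integrability and adaptedness are analytic identities. They hold near the zero section, so they hold everywhere. \qed

\pft Horizontal geodesics have period $2\pi$, so all geodesics of $\tX$ have period $2\pi|W|$. On a sphere all of whose geodesics are closed, all geodesics have the same least period. This is due to Gromoll and Grove \cite{GG1} for $m=2$, to Dittmer \cite{Di} for $m=3$, and to Radeschi and Wilking \cite{RW} for $m\ge4$. Burns and Leung \cite[Theorem 3.1]{BL} proved that an analytic Zoll metric on $S^m$ with entire Grauert tube is round.

Their definition of Zoll also asks that the geodesics be simple, but this is automatic. Their identification of the compactified tube with a quadric uses only that the geodesic flow is a free circle action and that the prime geodesics have index $m-1$; the latter follows from Morse theory on the free loop space. Each complexified geodesic is then an immersed rational curve of degree two, hence an embedded conic.

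So $\tX=S^m(1/d)$ for some $d>0$. Finally $f_v(t)=\tan(dt)/d$ has period $\pi$ by (\ref{pf}), so $d$ is an integer. \qed

\section{The Cohomology of a Regular Leaf}

In this section we study how a regular leaf lies in $S^n$. Coefficients are in $\Z_2$ unless stated otherwise. The mirrors of $W$ are connected great spheres in $\tX=S^m(1/d)$, so each has a well defined multiplicity. Let $M\ge1$ be the sum of these multiplicities, and put
$$k=m-1+M>M .$$
Fix a point $u\in\tX$ on no mirror, and let $L$ be its leaf.

Wiesendorf \cite[Theorem D]{Wie} proved that all leaves are $\Z_2$-taut if the leaf space is covered by a manifold all of whose points are taut. This applies to the round sphere $\tX$. In $S^n$ tautness means that nondegenerate height functions on $L$ are perfect. Consequently the regular sublevel sets of any height function inject into $L$ in homology (see \cite{TT,CR}).

\begin{lemma}\label{betti}
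We have $n-1=dk$. For $0\le j<d$ the groups $H^{jk}(L)$ and $H^{jk+M}(L)$ are $\Z_2$, and $H^i(L)=0$ for $jk+M<i<(j+1)k$.
\end{lemma}

\pf In the interval $(0,\pi)$, a geodesic from $u$ crosses each mirror $d$ times and has $d-1$ conjugate points, each of multiplicity $m-1$. By (\ref{focal}), $n-m=dM+(d-1)(m-1)$, which is the first assertion.

Let $q\in S^n$ be generic and let $\tilde q\in\tX$ represent its leaf. The critical points on $L$ of the distance from $q$ correspond to the geodesics of length $<\pi$ from $\tilde q$ to the points $wu$, $w\in W$. For each $w$ and each $0\le j<d$, exactly one of them has length between $j\pi/d$ and $(j+1)\pi/d$. By (\ref{focal}) its index is $jk+l$, where $l$ is the total multiplicity of the mirrors separating $wu$ from $(-1)^j\tilde q$. Since $W$ is simply transitive on chambers, each of the extreme values $l=0$ and $l=M$ occurs for exactly one $w$. Tautness completes the proof. \qed

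Let $z_j\in H^{jk}(L)$ and $y\in H^M(L)$ be the generators, and put $U=S^n\setminus L$. The basic normal fields identify a tube about $L$ with $L\times D^m$. Let $\omega$ generate the top cohomology of $S^{m-1}$. With any coefficient ring, write the restriction of $c\in H^i(U)$ to the boundary of the tube as
\begin{equation}\label{restr}
\iota(c)\times1+\delta(c)\times\omega,\qquad \iota(c)\in H^i(L),\quad\delta(c)\in H^{i-m+1}(L).
\end{equation}
Thus $\iota$ is induced by pushing $L$ off itself along a basic field. By the Mayer--Vietoris sequence, $\delta$ is an isomorphism for $0<i<n-1$. By Alexander duality, $H^{n-1}(U)=0$. Since $jk-m+1=(j-1)k+M$, we have $H^{jk}(U)=\Z_2$ for $0\le j<d$. Let $\zeta_j$ be its generator.

\begin{lemma}\label{link}
$\iota(\zeta_j)=z_j$ for $0\le j<d$.
\end{lemma}

\pf Let $j\ge1$. It suffices to find a $jk$-cycle in $L$ whose push-off has odd linking number with some cycle in $L$.

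Choose $q$ in the leaf of $(-1)^ju$, and put $\phi(x)=\cos(j\pi/d)-\langle q,x\rangle$. All horizontal geodesics from $q$ reach $L$ at time $j\pi/d$. Their end points form a sphere $C$ of dimension $m-1$, which is the critical set of $\phi|_L$ at level $0$. By (\ref{focal}), $C$ is a nondegenerate critical manifold of index $jk-m+1$. The projected geodesics arrive at $u$ once from each direction. So the direction of $\nabla\phi$, which is normal to $L$ along $C$, defines a diffeomorphism $g:C\to S^{m-1}$.

Let $D^-,D^+\subset L$ be small negative and positive disc bundles over $C$. Their dimensions are $jk$ and $(d-j)k$, with sum $n-1$. By tautness, $D^-$ can be completed to a cycle $Z^-$ by a chain in $L\cap\{\phi<0\}$, and $D^+$ to a cycle $Z^+$ by a chain in $L\cap\{\phi>0\}$.

Extend $g$ to $D^-$ by the bundle projection. Let $\psi$ be a cut-off function on $Z^-$, supported inside $D^-$ and equal to $1$ near $C$. Fix a unit vector $e\in\R^m$ and numbers $0<\eta\ll\tau\ll1$, and consider the homotopy
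$$G(x,t)=\big(x,\ \eta e-t\psi(x)g(x)\big)\in L\times D^m,\qquad x\in Z^-,\quad 0\le t\le\tau .$$
It starts at a push-off of $Z^-$. It ends in the open ball $\{\phi<0\}$ of $S^n$, because near $C$ the function $\phi$ decreases at a definite rate in the direction $-g$, while on the rest of $Z^-$ it is negative and bounded away from $0$. So the final cycle bounds in the complement of $Z^+$.

The homotopy meets $Z^+$ only where $x\in C$, $g(x)=e$ and $t=\eta$. This is a single point, and the intersection is transversal because $g|_C$ is a diffeomorphism. The linking number is therefore odd. \qed

\begin{lemma}\label{BSlemma}
There is a linear map $\partial:H^*(L)\to H^{*-M}(L)$ with $\partial y=1$ and $\partial(b\,\iota(c))=(\partial b)\,\iota(c)$ for all $b\in H^*(L)$ and $c\in H^*(U)$.
\end{lemma}

\pf Take a generic geodesic of length $\ell<\pi/d$ from $u$ into the chamber of $-u$. It crosses each mirror once, at times $t_1<\dots<t_s$, and since $m\ge2$ it avoids $Wu$ after time $0$. Let $h_t$ be the corresponding maps (\ref{ht}), put $p_i=h_{t_i}$, and define
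$$\mathcal B=\{(x_0,\dots,x_s)\in L^{s+1}:\ p_i(x_{i-1})=p_i(x_i)\mbox{ for all }i\}.$$
The projection $x_s:\mathcal B\to L$ is a bundle whose fibres are closed manifolds of dimension $M$. Let $\partial$ be $x_0^*$ followed by integration over these fibres.

For $0<t\le\ell$ the maps $h_t:L\to U$ are homotopic, and they all induce $\iota$. Hence $\iota(c)$ is a pull-back under every $p_i$, which gives $x_0^*\iota(c)=x_s^*\iota(c)$. The product formula follows.

Now fix $x\in L$ and put $q=h_\ell(x)$. A point of the fibre $\mathcal B_x$ describes a broken geodesic of length $\ell$ from $x_0$ to $q$, which is unbroken only for the point $(x,\dots,x)$. So $x_0$ maps all other points of $\mathcal B_x$ to points at distance $<\ell$ from $q$. At $(x,\dots,x)$ its differential has image $\bigoplus\ker dp_i$. By (\ref{focal}), this is the $M$-dimensional negative space of the Hessian of the distance from $q$ at the nondegenerate critical point $x$. Hence $x_0(\mathcal B_x)$ is nonzero in the homology of the sublevel set, and by tautness it is nonzero in $H_M(L)$. This says that $\partial y=1$. \qed

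\section{The Radius of the Universal Cover}

In this section we compute the products of the classes $z_j$ and deduce the bound on the curvature.

\begin{theorem}\label{radius}
$d\le2$.
\end{theorem}

\begin{lemma}\label{binom}
We have $\delta\zeta_j=yz_{j-1}$ for $1\le j<d$, and $z_iz_j=\binom{i+j}{i}z_{i+j}$ for $i+j<d$. Moreover $yz_{d-1}\ne0$, and $d$ is a power of $2$.
\end{lemma}

\pf By Lemmas \ref{link} and \ref{BSlemma}, $\partial(yz_j)=z_j$. So $yz_j$ generates $H^{jk+M}(L)$ for $0\le j<d$, and $\delta\zeta_j=yz_{j-1}$. Since $\omega^2=0$, (\ref{restr}) gives
$$\delta(\zeta_i\zeta_j)=y\,(z_{i-1}z_j+z_iz_{j-1})\qquad(1\le i,j<d).$$
We use induction on $i+j\le d$. The right hand side equals $\binom{i+j}{i}yz_{i+j-1}$ by the inductive hypothesis. If $i+j<d$ we conclude that $\zeta_i\zeta_j=\binom{i+j}{i}\zeta_{i+j}$, and we apply $\iota$. If $i+j=d$ the left hand side vanishes, because $H^{n-1}(U)=0$. So $\binom di$ is even for $0<i<d$, and $d$ is a power of $2$. \qed

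\pft Suppose that $d\ge4$, so that $j=d/2$ is even.

We first show that $\Sq^1\zeta_j=0$. It is enough to show that its image under $\delta$, which lies in $H^{(j-1)k+M+1}(L)$, vanishes. For $m\ge3$ this group is zero by Lemma \ref{betti}. For $m=2$ we have $k=M+1$ and
$$\delta\,\Sq^1\zeta_j=\Sq^1(yz_{j-1})=(\Sq^1y)z_{j-1}+yw,\qquad w=\iota(\Sq^1\zeta_{j-1}).$$
The first term is a multiple of $z_1z_{j-1}=jz_j=0$. The second lies in $H^{jk}(L)$, so it is a multiple of $z_j$. But $\partial z_j=(\partial1)z_j=0$, and therefore $w=\partial(yw)=0$.

It follows that $\zeta_j$ lifts to a class $\zeta\in H^{jk}(U;\Z_4)$, of even degree. Since $H^{n-1}(U;\Z_4)=0$, squaring (\ref{restr}) gives
$$0=\delta(\zeta^2)=2\,\iota(\zeta)\,\delta(\zeta)\quad\mbox{in }H^{n-m}(L;\Z_4).$$
This group is $\Z_4$, since $L$ has trivial normal bundle and so is orientable. Hence $\iota(\zeta)\delta(\zeta)$ vanishes modulo $2$. On the other hand its reduction is $yz_jz_{j-1}=\binom{d-1}{j}yz_{d-1}$, which is nonzero because $d$ is a power of $2$. This is a contradiction. \qed

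\section{The Bad Leaf Spaces}

In this section we treat case (b) of Theorem \ref{group}.

\begin{theorem}\label{bad}
In case (b), $X$ is the quotient of a weighted complex projective line by a dihedral group.
\end{theorem}

Let the corners $o_1,o_2$ have angles $\pi/a$ and $\pi/b$ with $a<b$. If there is only one corner, we call it $o_2$, put $a=1$, and let $o_1$ be any other boundary point. Let $m_1,m_2$ be the multiplicities of the two sides, and put $\sigma=(m_1+m_2)/2$. Let $L_i$ be the leaf over $o_i$. The unit normal spheres of $L_1$ and $L_2$ have dimensions
$$k_1=a\sigma+1\quad\mbox{and}\quad k_2=b\sigma+1 .$$
They carry isoparametric hypersurfaces $F_a$ and $F_b$ with $a$ and $b$ principal curvatures. By \cite{Mu}, $a,b\in\{1,2,3,4,6\}$, and $m_1=m_2$ unless $(a,b)=(2,4)$.

The sphere $S^n$ is the union of the normal disc bundles of $L_1$ and $L_2$, and $2\le k_1<k_2$. In this section we write $k=k_1+k_2$. For such a decomposition, \cite{Mu} and \cite{GH} give
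\begin{equation}\label{muenzner}
n-1=ek,\qquad e\in\{1,2\}.
\end{equation}
Both $L_i$ are simply connected. If $e=2$, the integral cohomology of $L_1$ is $\Z$ in degrees $0,k_2,k,k+k_2$, that of $L_2$ is $\Z$ in degrees $0,k_1,k,k+k_1$, and all other groups vanish.

The Jacobi field $Y_1$ is now a scalar function with simple zeros, and $Y_1(\pi)=0$ by (\ref{pf}). So the number $\mu$ of its zeros in $[0,\pi)$ does not depend on $v$. Our aim is to show that $\mu=2$.

\begin{lemma}\label{pq}
The number $\mu$ is even. For unit vectors $v$ at $o_2$ we have
$$\frac1{f_v(t)}=\lambda-\frac{p(\lambda,v)}{q(\lambda,v)},\qquad\lambda=\cot t,$$
where $p$ and $q$ are homogeneous polynomials of degrees $\mu-2$ and $\mu-1$, invariant under the dihedral group of order $2b$. Here $q=\prod(\lambda-\cot t_i)$, the product being over the zeros $t_i$ of $Y_1$ in $(0,\pi)$.
\end{lemma}

\pf The unit tangent bundle of the universal orbifold cover of $X$ is a lens space. Its fundamental group has order $(a+b)/\gcd(a,b)\ge3$ and is generated by a generic fibre. Since $Y_1(\pi)=0$, the geodesic flow at time $\pi$ maps generic fibres to generic fibres, with degree $\mathrm{sign}\,Y_1'(\pi)=(-1)^\mu$. This map is homotopic to the identity, so $\mu$ is even.

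At an interior point, (\ref{schur}) reads $1/f_v=\lambda-\langle(\lambda-S_v)^{-1}\beta,\beta\rangle$. Here $S_v$ is linear in $v$, and $\beta=A_{e_1}e_2$ for a horizontal orthonormal basis $e_1,e_2$. The last term is thus a homogeneous rational function of $(\lambda,v)$ of degree $-1$. Write it in lowest terms as $p/q$, with $q$ monic in $\lambda$. Its poles in $\lambda$ are simple and are the $\mu-1$ numbers $\cot t_i$, so $p$ and $q$ have the stated form. Their coefficients depend continuously on the unit vector $v$ and on its base point. The description therefore passes to the limit at $o_2$, where it is invariant under the local group. \qed

\begin{lemma}\label{model}
Suppose that $1/f_v=j(\cot jt-\rho^2\tan jt)$ for all unit vectors $v$ at $o_2$, with constants $j,\rho>0$. Then all geodesics from $o_2$ minimize until they meet at time $\pi/2j$. After multiplying distances by $j$, the space $X$ is a dihedral quotient of a weighted complex projective line.
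\end{lemma}

\pf Rescale so that $j=1$. Then $Y_1^{-2}=-(1/f_v)'=\csc^2t+\rho^2\sec^2t$. So the geodesics from $o_2$ meet at time $\pi/2$, and every point lies within distance $\pi/2$ of $o_2$. The curvature along these geodesics is
$$1+3\rho^2(\cos^2t+\rho^2\sin^2t)^{-2}.$$
An orbifold of constant curvature is covered by a manifold, so $\rho\ne1$. The curvature is then strictly monotone on $[0,\pi/2]$ and determines $t$. Hence the geodesics minimize on this interval, and $X$ is the region $0\le t\le\pi/2$, $0\le\theta\le\pi/b$ with metric $dt^2+Y_1^2d\theta^2$. The angle at the far end is $\pi/(b\rho)$, so $\rho=a/b$. This is a sector of the quotient of $S^3$ by the circle action with weights in the ratio $a:b$. \qed

\begin{lemma}\label{cases}
If $\mu\ne2$, then $\mu=4$, $e=2$, and $(a,b)$ is $(1,2)$, $(2,4)$ or $(3,6)$. Moreover, some geodesic from $o_2$ returns to $o_2$ at time $\pi/2$.
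\end{lemma}

\pf Consider the geodesic which leaves $o_2$ along the side of multiplicity $m_1$. It stays in mirrors of that multiplicity and visits $o_1$ and $o_2$ alternately. The antipodal map induces an isometry of $X$, which must fix $o_2$. So the geodesic visits each $o_i$ the same number $N\ge1$ of times in $[0,\pi)$.

Perturb it by a Jacobi field which does not vanish at these visits. In time $\pi$ the perturbed geodesic crosses the mirror containing the original one $\mu$ times. At each visit it also crosses all the other mirrors through the corner. So (\ref{focal}) gives $n-1=\mu(1+m_1)+N\kappa$, where $\kappa=(a+b)\sigma-2m_1>0$. Comparing with (\ref{muenzner}) we get
\begin{equation}\label{count}
(\mu-2e)(1+m_1)=(e-N)\kappa .
\end{equation}
Since $\mu\ge4$, this forces $e=2$ and $N\le2$.

Next we show that $k$ is odd. Let $\Sigma$ be the common boundary of the two disc bundles. Pull back to $\Sigma$ rational generators $u\in H^{k_1}(L_2)$, $x\in H^{k_2}(L_1)$ and $\gamma_i\in H^k(L_i)$. The $\gamma_i$ form a basis of $H^k(\Sigma)$ and have square zero, so $\gamma_1\gamma_2\ne0$ by Poincar\'e duality. The two Gysin sequences show that $ux=c_1\gamma_1+c_2\gamma_2$ with $c_1c_2\ne0$. As $u^2=0$, squaring gives $1+(-1)^k=0$. Thus $(a+b)\sigma=k-2$ is odd.

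Suppose that $(a,b)$ is neither $(1,2)$ nor $(2,4)$. Then $b\ge3$, and both $m_1=m_2=\sigma$ and $a+b$ are odd. The known multiplicities of isoparametric hypersurfaces \cite{Ab,CR} give $\sigma=1$. In this case $F_1,F_2,F_3,F_4,F_6$ have trivial $\pi_2$, and their fundamental groups are
$$\Z,\quad\Z^2,\quad Q_8,\quad\Z\times\Z_2,\quad Q_8 .$$
A regular leaf $L$ fibres over $L_1$ with fibre $F_a$, and over $L_2$ with fibre $F_b$. Since $L_1$ is $3$-connected, $\pi_1(L)=\pi_1(F_a)$ and $\pi_2(L)=0$. If $a=1$, then $\pi_2(L_2)=\Z$, so $\pi_1(F_b)$ is an extension of $\Z$ by $\Z$, which is impossible for $b\ge3$. If $a\ge2$, then $L_2$ is $2$-connected and $\pi_1(F_a)=\pi_1(F_b)$, so $(a,b)=(3,6)$.

In each of the three cases we may label the sides so that $m_1$ is odd. As $\kappa$ is odd, (\ref{count}) gives $N=2$ and $\mu=4$. Since $b$ is even, the geodesic retraces its path each time it reaches $o_2$. So its visits to $o_2$ are equally spaced, at intervals of $\pi/2$. \qed

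\begin{lemma}\label{four}
If $\mu=4$, the hypothesis of Lemma \ref{model} holds with $j=2$.
\end{lemma}

\pf Since $b$ is even, $p$ and $q$ are even in $v$. Thus $q=\lambda(\lambda^2-Q)$, where $Q=\cot^2t_1$ and $0<t_1<\pi/2$. The residue of $1/f_v=Y_0/Y_1$ at a zero $t_i$ of $Y_1$ is $Y_1'(t_i)^{-2}$, and $1/f_v$ is odd in $t$. Hence
$$1/f_v=\cot t-w\tan t+c\,\big(\cot(t-t_1)+\cot(t+t_1)\big)$$
with positive functions $w,c$ of $v$. This gives $p=\alpha\lambda^2-wQ$, where $\alpha=w+2c(1+Q)$. By Lemma \ref{pq}, $\alpha$ is constant, while $Q$ and $wQ$ are invariant quadratic forms in $v$. They are therefore affine functions of $\cos^2\theta$, where $\theta$ is the angle between $v$ and a mirror.

Since $Y_1(\pi/2)=0$ for all $v$, all geodesics from $o_2$ meet at time $\pi/2$, and by Lemma \ref{cases} they meet at $o_2$. Restarting a geodesic there replaces $(w,c,Q)$ by $(1/w,\,c/w,\,1/Q)$. Equating the two expressions for $\alpha$ gives
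$$wQ=\frac{Q(Q+\alpha)}{\alpha Q+1}.$$
If $Q$ were not constant, the right hand side would be an affine function of $Q$. This would force $\alpha=1$, hence $w=1$ and $c=0$, which is false. So $Q$, $w$ and $c$ are constant, and restarting shows that $Q=w=1$. Thus $1/f_v=2(\cot2t-c\tan2t)$. \qed

\pft If $\mu=2$, invariance gives $q=\lambda$, and $p$ is a positive constant. Lemma \ref{model} with $j=1$ then proves the theorem. It remains to exclude $\mu=4$.

In that case Lemmas \ref{model} and \ref{four} apply. If $a=1$, take $o_1$ to be the point at distance $\pi/4$ from $o_2$. The tubes about $L_2$ are then isoparametric hypersurfaces with four principal curvatures and focal manifolds $L_1,L_2$. Since $b=2a$, the multiplicities are $r=k_1\ge2$ and $k_2=2r-1$. We compute the Stiefel--Whitney class $w_r$ of the normal bundle $\nu$ of $L_2$ in two ways.

Cecil, Chi and Jensen \cite{CCJ} proved that such a family with $k_2\ge2k_1-1$ comes from a Clifford system as in \cite{FKM}. The system acts on $\R^{6r}$ and has $r+1$ or $2r$ members. The dimensions of Clifford modules leave only one possibility: there are $r+1$ members, $r\in\{2,4,8\}$, and there are three irreducible summands. Let $E_\pm\to S^r$ be the eigenbundles over the unit sphere of the system. Then $L_2$ is the sphere bundle of $E_+$, and $\nu$ is stably the pull-back of $E_-$ \cite{FKM}. As $E_-$ is a sum of three Hopf bundles, $w_r(\nu)\ne0$.

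Now we use the slice at $o_2$. If $b=2$, it splits $\nu$ into two bundles of rank $r$. The sphere bundle of each is a boundary leaf diffeomorphic to $L_1$, and $H^r(L_1;\Z_2)=0$. By the Gysin sequence, both summands have nonzero $w_r$ in $H^r(L_2;\Z_2)=\Z_2$. Hence $w_r(\nu)=0$, a contradiction.

If $b=4$ or $6$, then $r=4$ or $8$. The structure group of $\nu$ reduces to the identity component of the automorphism group of the slice \cite{MR}. The slices in question and their automorphism groups are known \cite{CR,Ch,DN,DV}. For $b=4$ the group lies in one of
$$SO(2)\!\cdot\! SO(r),\qquad U(2)\!\cdot\! U(4),\qquad Sp(2)\!\cdot\! Sp(2),$$
acting on $\R^2\otimes\R^r$, $\C^2\otimes_\C\C^4$ and $\HH^2\otimes_\HH\HH^2$ respectively. For $b=6$ we have $r=4$, and the group is $Sp(1)\!\cdot\! Sp(1)$ acting on $\HH\otimes_\HH\mathrm{Sym}^3\C^2$.

Pull $\nu$ back by a generator of $\pi_r(L_2)=H_r(L_2;\Z)$. Over $S^r$ the class $w_r$ is additive in the clutching function, so we may consider one factor of the group at a time. Every factor but the very last acts as the sum of two isomorphic real representations, and so contributes zero. For the last, $c_2(\mathrm{Sym}^3\C^2)=10\,c_2(\C^2)$ is even, so $w_4$ vanishes as well. Again $w_r(\nu)=0$, a contradiction. \qed

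\section{Proof of the Main Theorem}

We now assemble Theorem \ref{main}. If $\F$ has no singular leaf, then by \cite{LW} the space $X$ is $S^n$ itself, $S^8(1/2)$, or a weighted projective space. Otherwise Theorem \ref{group} applies. In case (a), Theorems \ref{round} and \ref{radius} show that $X$ is the quotient of $S^m(1)$ or $S^m(1/2)$ by a finite reflection group. Case (b) is Theorem \ref{bad}. \qed

\section{Rigidity for Bases with Boundary}

{\bf Proof of Theorem \ref{bdry}}: The leaf space $X$ has bounded curvature, so it is a Riemannian orbifold by \cite{LT}. By \cite[Theorem 1.6]{Ly}, it has boundary exactly when $\F$ has a singular leaf. If there is no boundary, then $S^n\to X$ is a Riemannian submersion, and so is a Hopf fibration \cite{GG2,Wil}.

If there is a boundary, we are in case (a) of Theorem \ref{group}, because $X$ has no corners. Any two mirrors would meet, so there is only one. By Theorem \ref{main}, $X$ is a hemisphere of curvature $1$ or $4$. Radeschi \cite{Rad} proved that a foliation of $S^n$ whose leaf space is a hemisphere of curvature $4$ is a Clifford foliation. In curvature $1$, Lemma \ref{betti} gives $M=n-m$, so the boundary leaves are points. Then $\F$ is the spherical suspension of its slice at such a point, and that slice consists of the orbits of $SO(M+1)$ on $\R^{m-1}\oplus\R^{M+1}$. \qed

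\noindent{\bf Remark}: When $X$ has corners, Theorem \ref{main} describes the leaf space but does not classify $\F$ up to congruence. In curvature $4$ such a classification must include, besides the composed Clifford foliations of \cite{Rad}, two homogeneous foliations of $S^{31}$ \cite{GR}. Nor have we determined which pairs $(a,b)$ occur in Section 7; the pair $(1,2)$ does \cite{GL}.

\end{document}
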